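\documentclass[12pt]{amsart}
\usepackage{url,cite,hyperref,amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\nd}{\textup{dim}_{\textup{nuc}}}
\newcommand{\fd}{\textup{dim}_{\textup{fin}}}
\newcommand{\dr}{\textup{dr}}
\newcommand{\Prim}{\textup{Prim}}
\newcommand{\tr}{\textup{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mz}{\mathcal{Z}}

\numberwithin{equation}{section}

\title[The nuclear dimension of nilpotent group C*-algebras]{Nilpotent group C*-algebras have nuclear dimension equal to the first Betti number}
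\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the nuclear dimension and the decomposition rank of the C*-algebra of a discrete nilpotent group both equal the torsion free rank of its abelianization. For a virtually nilpotent group the same formula holds with the abelianization of any nilpotent subgroup of finite index. When the group is finitely generated we also obtain a formula for every quotient of the group C*-algebra, and hence for every twisted group C*-algebra. The proof rests on a method for gluing approximations along $\mz$-stable fibers without adding colors.
\end{abstract}

\maketitle

\section{Introduction}

Decomposition rank \cite{KW} and nuclear dimension \cite{WZ} extend covering dimension to nuclear C*-algebras. For simple unital C*-algebras the only finite values are $0$ and $1$ \cite{CETWW}, so there the main issue is finiteness. For group C*-algebras every value occurs, and Problem LXXXIV of \cite{STW} asks for this invariant of an amenable group to be computed. We compute it for all virtually nilpotent groups.

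Let $G$ be finitely generated and nilpotent, with Hirsch number $h(G)$. Eckhardt and McKenney \cite{EM} proved that $\nd(C^*(G))\leq 10^{h(G)-1}h(G)!$. With Gillaspy \cite{EGM} they improved this to $\dr(C^*(G))\leq 2\cdot h(G)!-1$ and allowed $G$ to be virtually nilpotent. Eckhardt and Wu \cite{EW} obtained finite nuclear dimension for virtually polycyclic groups. Exact values are known for finitely generated virtually abelian groups: Chan, Lippert, Moutzouris and Weld \cite{CLMW} showed that the answer is $h(G)$, and Glebe, Karmakar and Moutzouris \cite{GKM} extended this to rational twists. To our knowledge the value had not been determined for any finitely generated nilpotent group that is not virtually abelian.

In general the answer is smaller than the Hirsch number. Let $G$ be a discrete group with a nilpotent subgroup $N$ of finite index. Our main result (Theorem \ref{thm:main}) is that
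\begin{equation*}
\nd(C^*(G))=\dr(C^*(G))=\dim_\Q\big((N/[N,N])\otimes\Q\big).
\end{equation*}
Finite generation is not assumed. For nilpotent $G$ this says that $C^*(G)$ has the same dimension as its largest commutative quotient. For instance the integer Heisenberg group has dimension $2$, as does the free nilpotent group on two generators of any class.

When $G$ is finitely generated we can treat the C*-algebra $A$ generated by an arbitrary unitary representation of $G$. Unless $A$ is AF, both invariants equal the larger of $1$ and the dimension of the space of finite dimensional irreducible representations of $A$ (Theorem \ref{thm:quotient}). This covers twisted group C*-algebras (Theorem \ref{thm:twisted}).

Several earlier results concern the case in which there are no finite dimensional representations. Enstad and Vilalta \cite{EV} showed that nowhere scattered twisted C*-algebras of finitely generated nilpotent groups absorb the Jiang--Su algebra $\mz$. The recent preprint \cite{OAI} proves $\mz$-stability for all separable nowhere scattered C*-algebras of finite nuclear dimension, and that $\nd(A\otimes\mz)\leq1$ for all separable nuclear $A$. We do not use these results. They do not apply to $C^*(G)$, which always has a one dimensional representation. Our difficulty is that the subhomogeneous and the $\mz$-stable quotients of $C^*(G)$ are interlaced, as the rational and irrational rotation algebras are for the Heisenberg group.

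We now describe the proof. As in \cite{EM,EGM} we fiber $C^*(G)$ over a compact space $X$ and induct on the Hirsch number. Those papers reassemble the fibers with an estimate of Carri\'on \cite{Carrion}, which multiplies the number of colors by $\dim(X)+1$ at every step. We reassemble them at no cost.

In Section \ref{sec:fields} we study those $A$ for which the map $a\mapsto a\otimes k\in A\otimes\mz$ can be approximated with a single color, where $k\in\mz$ is a positive contraction with Lebesgue spectral measure. Two color approximations then come from $1=k+(1-k)$. For simple C*-algebras this mechanism was developed in \cite{MS,SWW,BBSTWW}. We show that the one color property passes from the fibers of a $C(X)$-algebra to the whole algebra. The idea of using orthogonal families in $C(X)\otimes\mz$ to remove the dependence on $X$ is due to Tikuisis and Winter \cite{TiW}.

In Section \ref{sec:gluing} we cut $X$ into small pieces, along walls over which the algebra is $\mz$-stable. Over each piece we use the approximations of a single fiber. The walls call for two further colors, and we show that these can be merged into two of the colors already present. Reuse of colors goes back to Brake and Winter \cite{BW}. In work on extensions the merging is done by a uniqueness theorem (see \cite{EFS} and its references); here it is done by an explicit path of self-adjoint elements.

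Finally, in Section \ref{sec:main} we build $X$ from the last non-trivial term of the lower central series, in place of the center. With this choice all but countably many fibers are $\mz$-stable, so walls are plentiful. The remaining fibers come from groups with smaller Hirsch number and the same Betti number.

\section{Preliminaries}

All groups are discrete, and $u_g$ denotes the canonical unitary of $g\in G$ in $C^*(G)$ or in a quotient of it. We use the abbreviations c.p., c.p.c.\ and u.c.p.\ for completely positive, completely positive contractive and unital completely positive.

\subsection{Facts about Virtually Nilpotent Groups}

\subsubsection{Group Theoretic Facts} \label{sec:groupfacts}
The following standard facts can be found in \cite{Segal,HMR}. For a nilpotent group $N$ put
\begin{equation*}
b(N)=\dim_\Q\big((N/[N,N])\otimes\Q\big)\in\{0,1,\dots,\infty\}.
\end{equation*}
If the image of a subgroup $N_0\leq N$ spans $(N/[N,N])\otimes\Q$, then $N_0$ and $N$ have the same rational Mal'cev completion, and so $b(N_0)=b(N)$. This applies in particular when $N_0$ has finite index, which justifies the next definition.

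\begin{definition}
If $G$ is virtually nilpotent, we set $b(G)=b(N)$, where $N$ is any nilpotent subgroup of finite index in $G$.
\end{definition}

Dividing by a finite normal subgroup does not change $b(G)$.

Suppose $G$ is finitely generated and virtually nilpotent. Then $G$ has a finitely generated, torsion free, nilpotent normal subgroup $N$ of finite index. If $G$ is infinite then $b(G)\geq1$, and if $N$ is abelian then $b(G)=h(G)$. The Hirsch number is unchanged on passing to a subgroup of finite index, and it drops on dividing by an infinite normal subgroup. The factors $Z_i(N)/Z_{i-1}(N)$ of the upper central series of $N$ are torsion free, and an element of $N$ with finite conjugacy class lies in $Z(N)$.

\subsubsection{Representation Theoretic Facts}
The next lemma is known in various forms (see \cite{Howe,CM,EGM,EW}). We include a proof of the form we need.

\begin{lemma} \label{lem:faithful}
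Let $H$ be a finitely generated group with a torsion free nilpotent normal subgroup $N$ of finite index. Suppose that $L=Z(N)$ is central in $H$, and let $\chi:L\to\T$ be an injective homomorphism. Let $B$ be the quotient of $C^*(H)$ by the relations $u_z=\chi(z)1$, $z\in L$. Then $B$ is a finite direct sum of simple C*-algebras, each with a unique tracial state.
\end{lemma}

\begin{proof}
Let $\tau$ be a tracial state on $B$ and write $\tau(g)=\tau(u_g)$. We have $\tau(g)=0$ in either of the following situations.
\begin{enumerate}
\item[(a)] Two distinct conjugates of $g$ lie in the same coset of $L$.
\item[(b)] There are conjugates $g_1,g_2,\dots$ of $g$ with $\tau(g_i^{-1}g_j)=0$ for $i\neq j$.
\end{enumerate}
In (a) we get $\tau(g)=\chi(z)\tau(g)$ with $\chi(z)\neq1$. In (b) we apply Bessel's inequality to the vector $1$ and the orthonormal sequence $(u_{g_j})$ in $L^2(B,\tau)$.

We show by induction on $i\geq2$ that $\tau$ vanishes on $Z_i(N)\setminus Z_{i-1}(N)$. Given $g$ in this set, choose $x\in N$ with $c=g^{-1}xgx^{-1}\in Z_{i-1}(N)\setminus Z_{i-2}(N)$. If $i=2$ then (a) applies. If $i>2$, the conjugate $x^jgx^{-j}$ equals $gc^j$ modulo $Z_{i-2}(N)$. Since $Z_{i-1}(N)/Z_{i-2}(N)$ is torsion free, the induction hypothesis shows that (b) applies. Thus $\tau$ vanishes on $N\setminus L$.

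Let $H_f$ be the normal subgroup of elements of $H$ with finite conjugacy class. If $g\notin H_f$, then $g$ has infinitely many $N$-conjugates, and they all lie in $gN$. Either two of them share a coset of $L$ and (a) applies, or no two do and (b) applies. So $\tau$ is determined by its restriction to $C=\textup{span}\{u_g:g\in H_f\}\subseteq B$.

As $H_f\cap N=L$, the algebra $C$ is finite dimensional. Conjugation by $H$ permutes its minimal central projections. Let $p_1,\dots,p_m$ be the sums over the orbits; these are central in $B$. Each $p_iC$ has just one $H$-invariant tracial state, so $p_iB$ has at most one tracial state.

Now $B$ is a twisted group C*-algebra of the amenable group $H/L$, so it has a faithful tracial state \cite[Theorem 3.11]{PR}. Hence $p_iB$ has a unique tracial state, and this state is faithful. By amenability every non-zero quotient of $C^*(H)$ has a state fixed by conjugation by $H$, that is, a tracial state. It follows that $p_iB$ has no non-zero proper ideal.
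\end{proof}

\subsection{C*-facts}

\subsubsection{Order zero maps} \label{sec:oz}
Write $t$ for the identity function on $[0,1]$. By \cite{WZ09}, a c.p.\ map $\varphi:E\to B$ with $E$ unital has order zero exactly when
\begin{equation} \label{eq:oz}
\varphi(y)\varphi(z)=\varphi(1)\varphi(yz)\qquad(y,z\in E).
\end{equation}
In that case $\varphi=\varphi(1)\pi(\cdot)$ for a $*$-homomorphism $\pi:E\to B^{**}$ commuting with $\varphi(1)$. For continuous $f$ with $f(0)=0$, the map $f(\varphi)=f(\varphi(1))\pi(\cdot)$ takes values in $B$, and it is c.p.\ order zero if $f\geq0$. If $\varphi$ is contractive, then $t\otimes y\mapsto\varphi(y)$ extends to a $*$-homomorphism on $C_0(0,1]\otimes E$.

If $E$ is finite dimensional then $C_0(0,1]\otimes E$ is projective \cite{Loring}. So c.p.\ order zero maps from $E$ lift along quotient maps. Projectivity also gives the following stability property. For each $\eps>0$ there is $\eta>0$, depending only on $E$ and $\eps$, such that any c.p.c.\ map from $E$ to a C*-algebra $B$ that satisfies \eqref{eq:oz} up to $\eta$ on contractions is within $\eps$ of a c.p.c.\ order zero map $E\to B$.

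\subsubsection{Dimension} \label{sec:dim}
Recall that $\dr(A)\leq d$ if the identity of $A$ is a point-norm limit of compositions of c.p.c.\ maps
\begin{equation*}
A\xrightarrow{\ \psi\ }E_0\oplus\cdots\oplus E_d\xrightarrow{\ \varphi\ }A,
\end{equation*}
where each $E_i$ is finite dimensional and each $\varphi|_{E_i}$ has order zero. The indices $i$ are the \textbf{colors}. For nuclear dimension only the maps $\varphi|_{E_i}$, and not their sum, need be contractive. Thus $\nd\leq\dr$.

We use the following from \cite{KW,WZ}. Neither invariant increases on passing to ideals or quotients, and upper bounds pass to inductive limits. For separable algebras each vanishes exactly on the AF algebras. For separable continuous trace algebras each equals the covering dimension of the spectrum.

\begin{definition}
Let $\Prim_n(A)$ be the space of kernels of $n$-dimensional irreducible representations of $A$. We set $\fd(A)=\sup_n\dim\Prim_n(A)$, with $\fd(A)=0$ if all of these spaces are empty.
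\end{definition}

Let $A$ be separable. Since $\Prim_n(A)$ is the spectrum of a homogeneous subquotient of $A$, we have $\fd(A)\leq\nd(A)$. Also $\fd$ does not increase on passing to quotients. We gather the dimension estimates that we import.

\begin{theorem} \label{thm:known}
\begin{enumerate}
\item[(i)] \textup{(\cite{Winter04})} If $A$ is separable and subhomogeneous, then $\dr(A)=\fd(A)$.
\item[(ii)] \textup{(\cite{CLMW})} If $G$ is finitely generated and virtually abelian, then $\nd(C^*(G))=h(G)$.
\item[(iii)] \textup{(\cite{EGM})} If $G$ is finitely generated and virtually nilpotent, then $\dr(C^*(G))$ is finite. Consequently each simple quotient of $C^*(G)$ is quasidiagonal \textup{\cite{KW}}, and is either a matrix algebra or $\mz$-stable \textup{\cite{Winter12}}.
\end{enumerate}
\end{theorem}

\subsubsection{$C(X)$-algebras}
Let $X$ be a compact metrizable space. A unital \textbf{$C(X)$-algebra} is a unital C*-algebra $A$ with a unital $*$-homomorphism from $C(X)$ to its center. Replacing $X$ by a closed subset, we always assume that this map is injective. For $W\subseteq X$ closed put $A_W=A/\overline{C_0(X\setminus W)A}$. The \textbf{fiber} at $x$ is $A_x=A_{\{x\}}$, and $a_x$ is the image of $a\in A$ in $A_x$. The function $x\mapsto\|a_x\|$ is upper semicontinuous with maximum $\|a\|$. The $C(X)$-algebra $A\otimes\mz$ has fibers $A_x\otimes\mz$.

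\begin{theorem}[{\cite[Theorem 4.6]{HRW}}] \label{thm:HRW}
If $X$ is finite dimensional, then a separable $C(X)$-algebra whose fibers are all $\mz$-stable is $\mz$-stable.
\end{theorem}

\subsubsection{The Jiang--Su algebra}
Let $\tau_\mz$ be the unique tracial state of $\mz$. Call a positive contraction $l\in\mz$ \textbf{diffuse} if its spectral measure with respect to $\tau_\mz$ has no atoms and has support $[0,1]$. Call it \textbf{uniform} if this measure is Lebesgue measure. If $l$ is diffuse, then its distribution function $f$ is a homeomorphism of $[0,1]$ and $f(l)$ is uniform. A tensor product of diffuse elements is diffuse in $\mz\otimes\mz\cong\mz$. We need three more facts.
\begin{enumerate}
\item[(Z1)] For each $n$ there is a $*$-homomorphism $\rho_n:C_0(0,1]\otimes M_n\to\mz$ with $\tau_\mz(\rho_n(f\otimes y))=\tr(y)\int_0^1f$, where $\tr$ is the normalized trace \cite[Theorem 2.1]{Rordam}.
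\item[(Z2)] Any two uniform elements of $\mz$ are approximately unitarily equivalent (see \cite[Theorem 2.1]{Rordam} or \cite[Theorem 4]{CE}).
\item[(Z3)] If $B$ is separable, unital and $\mz$-stable, there are unital $*$-homomorphisms $\theta_m:B\otimes\mz\to B$ with $\theta_m(b\otimes1)\to b$ for all $b\in B$ \cite[Theorem 2.2]{ToW}. In particular the unital embeddings $z\mapsto\theta_m(1\otimes z)$ are asymptotically central.
\end{enumerate}

Finally we record a special case of a uniqueness theorem. Here $\omega$ is a free ultrafilter, and the limit trace $\tau_\omega$ is the only tracial state on the ultrapower $B_\omega$ by \cite[Theorem 8]{Ozawa}.

\begin{theorem}[{\cite[Theorem 5.5]{BBSTWW}}] \label{thm:unique}
Let $A$ and $B$ be simple, separable, unital and nuclear, and suppose $B$ is $\mz$-stable with a unique tracial state $\tau$. Let $\phi_1:A\to B_\omega$ be a unital $*$-homomorphism and $\phi_2:A\to B_\omega$ a c.p.c.\ order zero map with $\tau_\omega\circ\phi_1=\tau_\omega\circ\phi_2^m$ for all $m\geq1$, where $\phi_2^m=\phi_2(1)^{m-1}\phi_2$. If $k\in\mz_+$ has spectrum $[0,1]$, then $\phi_1(\cdot)\otimes k$ and $\phi_2(\cdot)\otimes k$ are unitarily equivalent in $(B\otimes\mz)_\omega$.
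\end{theorem}

\section{Stability of one color approximations under fields} \label{sec:fields}

In this section we isolate what it means to be one color of a decomposition rank approximation. We then show that if $a\mapsto a\otimes k$ needs only one color in each fiber of a $C(X)$-algebra, it needs only one color globally.

A \textbf{test set} in a unital C*-algebra $A$ is a finite self-adjoint set of contractions that contains $1$. We identify $A$ with $A\otimes1$ in tensor products.

\begin{definition}
Let $A\subseteq B$ be a unital inclusion, $\mf\subseteq A$ a test set and $\eps>0$. A positive element $e\in B$ is \textbf{$(\mf,\eps)$-monochromatic} if there are a finite dimensional C*-algebra $E$, a u.c.p.\ map $\psi:A\to E$ and a c.p.\ order zero map $\varphi:E\to B$ with
\begin{equation*}
\|\varphi\psi(x)-xe\|\leq\eps\qquad(x\in\mf).
\end{equation*}
\end{definition}

Notice that $\|\varphi(1)-e\|\leq\eps$. Any positive element within $\delta$ of $e$ is $(\mf,\eps+\delta)$-monochromatic, with the same maps. The next lemma is implicit in \cite{KW}.

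\begin{lemma} \label{lem:dr}
A unital C*-algebra $A$ has $\dr(A)\leq d$ if and only if for every test set $\mf$ and $\eps>0$ there are $(\mf,\eps)$-monochromatic elements $e_0,\dots,e_d\in A$ with $\|\sum_ie_i-1\|\leq\eps$.
\end{lemma}

\begin{proof}
Given such elements, with maps $\psi_i,\varphi_i$, put $\psi=\bigoplus\psi_i$ and $\varphi=\sum\varphi_i$. Then $\|\varphi\psi(x)-x\|\leq(d+2)\eps$ on $\mf$. Since $\psi$ is unital, $\|\varphi\|\leq1+(d+2)\eps$. Rescaling $\varphi$ shows that $\dr(A)\leq d$.

For the converse we may assume that $\mf$ consists of unitaries, since these span $A$. Take $\psi=\bigoplus\psi_i$ and $\varphi=\sum\varphi_i$ as in Section \ref{sec:dim}, with error at most $\eta$ on $\mf$. By Stinespring's theorem,
\begin{equation*}
\|\varphi(yz)-\varphi(y)\varphi(z)\|\leq\|\varphi(yy^*)-\varphi(y)\varphi(y)^*\|^{1/2}\|z\|.
\end{equation*}
For $u\in\mf$ and $y=\psi(u)$ we have $1-2\eta\leq\varphi(y)\varphi(y)^*\leq\varphi(yy^*)\leq1$. Taking $z=1_{E_i}$ and $e_i=\varphi_i(1)$ gives $\|\varphi_i\psi_i(u)-ue_i\|\leq\sqrt{2\eta}+\eta$. Moreover $1-\eta\leq\varphi\psi(1)\leq\varphi(1)\leq1$. Hence $\|\sum e_i-1\|\leq\eta$ and $\|\varphi_i(1-\psi_i(1))\|\leq\eta$. So, at a further cost of $\eta$, we may replace $\psi_i$ by the u.c.p.\ map $\psi_i+\mu(\cdot)(1-\psi_i(1))$, where $\mu$ is any state on $A$.
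\end{proof}

\begin{definition}
A unital C*-algebra $A$ has \textbf{property (C)} if there is a diffuse $l\in\mz$ such that $1\otimes l\in A\otimes\mz$ is $(\mf,\eps)$-monochromatic for every test set $\mf\subseteq A$ and every $\eps>0$.
\end{definition}

Finite dimensional C*-algebras clearly have (C). Tensoring the maps with the identity of $M_n$ shows that (C) passes from $A$ to $M_n\otimes A$.

\begin{lemma} \label{lem:C}
Suppose $A$ has property \textup{(C)}. Then the defining condition holds for every diffuse element of $\mz$. If $A$ is also separable and $\mz$-stable, then $\dr(A)\leq1$.
\end{lemma}

\begin{proof}
Fix $\mf$ and choose maps $\psi_n,\varphi_n$ as in the definition with $\varphi_n\psi_n(x)\to x\otimes l$ on $\mf$. For continuous $f$ with $f(0)=0$ we have
\begin{equation*}
f(\varphi_n)\psi_n(x)\to x\otimes f(l)\qquad(x\in\mf).
\end{equation*}
Indeed, if $f(r)=rq(r)$ with $q$ a polynomial then $f(\varphi_n)=q(\varphi_n(1))\varphi_n$, and the general case follows by uniform approximation. By (Z2), any diffuse element is approximately unitarily equivalent to $f(l)$ for some increasing homeomorphism $f$ of $[0,1]$. Unitaries of $1\otimes\mz$ commute with $A$, so the first claim follows.

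For the second, let $k$ be uniform and let $\theta_m$ be as in (Z3). For large $m$ the elements $\theta_m(1\otimes k)$ and $\theta_m(1\otimes(1-k))$ are $(\mf,\eps)$-monochromatic in $A$, and their sum is $1$. Apply Lemma \ref{lem:dr}.
\end{proof}

The following is the argument used to bound decomposition rank in \cite{BBSTWW}.

\begin{lemma} \label{lem:simple}
A simple, separable, unital, nuclear, quasidiagonal C*-algebra $A$ with a unique tracial state has property \textup{(C)}.
\end{lemma}

\begin{proof}
Choose asymptotically multiplicative u.c.p.\ maps $\psi_n:A\to M_{r_n}$. Then $\tr\circ\psi_n$ converges pointwise to the unique tracial state $\tau_A$. Using (Z1), define c.p.c.\ order zero maps $\iota_n:M_{r_n}\to\mz$ by $\iota_n(y)=\rho_{r_n}(t^{1/n}\otimes y)$.

Let $B=A\otimes\mz$ and define $\phi_1,\phi_2:A\to B_\omega$ by $\phi_1(x)=x\otimes1$ and $\phi_2(x)=(1\otimes\iota_n\psi_n(x))_n$. Then $\phi_2$ has order zero, and
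\begin{equation*}
\tau_\omega(\phi_2^m(x))=\lim_{n\to\omega}\tr(\psi_n(x))\int_0^1t^{m/n}\,dt=\tau_A(x).
\end{equation*}
Let $k$ be uniform. Theorem \ref{thm:unique} gives unitaries $v_n\in A\otimes\mz\otimes\mz$ with
\begin{equation*}
\lim_{n\to\omega}\|v_n(1\otimes\iota_n\psi_n(x)\otimes k)v_n^*-x\otimes1\otimes k\|=0\qquad(x\in A).
\end{equation*}
The maps $y\mapsto v_n(1\otimes\iota_n(y)\otimes k)v_n^*$ have order zero, and $1\otimes k$ is diffuse in $\mz\otimes\mz\cong\mz$.
\end{proof}

The next lemma says that a diffuse element can change sign while its absolute value hardly moves. It drives both this section and the next.

\begin{lemma} \label{lem:path}
Let $l\in\mz$ be diffuse and $\eps>0$. There is a norm continuous path $(w(s))_{s\in[0,1]}$ of self-adjoint contractions in $\mz$ such that
\begin{equation*}
w(0)\leq0,\qquad w(1)\geq0,\qquad\big\||w(s)|-l\big\|\leq\eps\quad\text{for all }s.
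\end{equation*}
\end{lemma}

\begin{proof}
We start in $M_n$, with $\Delta=\textup{diag}(1/n,2/n,\dots,1)$. For $\sigma\in\{\pm1\}^n$ put $\Delta_\sigma=\textup{diag}(\sigma_jj/n)$. The following moves connect matrices of this form through self-adjoint contractions $y$ with $\||y|-\Delta\|\leq1/n$.

First, we may reverse $\sigma_1$ along a straight line. Second, we may exchange $\sigma_j$ and $\sigma_{j+1}$. To do so, shrink entry $j+1$ to modulus $j/n$, conjugate by a path of rotations that exchanges coordinates $j$ and $j+1$, and then restore the modulus of entry $j+1$. The absolute value is constant during the rotation, because it is scalar on the block being rotated.

By repeatedly changing the first sign to $+1$ and carrying it to the right, we obtain a path $w_0$ from $-\Delta$ to $\Delta$ with $\||w_0(s)|-\Delta\|\leq1/n$.

For $\gamma>0$ put $l_\gamma=\rho_n(t^\gamma\otimes\Delta)$ and $w(s)=\rho_n(t^\gamma\otimes w_0(s))$. Then $\||w(s)|-l_\gamma\|\leq1/n$. The distribution function of $l_\gamma$ is
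\begin{equation*}
f_\gamma(r)=\frac1n\sum_{j=1}^n\min\{1,(nr/j)^{1/\gamma}\}.
\end{equation*}
So $l_\gamma$ is diffuse, and $|f_\gamma(r)-r|\leq2/n$ on $[0,1]$ once $(1-1/n)^{1/\gamma}\leq1/n$. Each $|w(s)|$ is then within $3/n$ of the uniform element $f_\gamma(l_\gamma)$. By (Z2) this proves the lemma for uniform $l$.

In general, let $f$ be the distribution function of $l$. Take a path for $f(l)$ with sufficiently small error, and apply to it the odd extension of $f^{-1}$.
\end{proof}

\begin{lemma} \label{lem:partition}
Let $U_1,\dots,U_n$ be an open cover of a compact metrizable space $X$, let $k\in\mz$ be uniform and let $\eps>0$. There are pairwise orthogonal positive contractions $c_1,\dots,c_n\in C(X,\mz)$ such that $c_j$ vanishes off $U_j$ and $\|\sum_jc_j-k\|\leq\eps$.
\end{lemma}

\begin{proof}
Choose continuous $g_j:X\to[0,1]$, vanishing off $U_j$, with $\max_jg_j(x)=1$ for all $x$. Let $w$ be a path from Lemma \ref{lem:path} for $k$ with error $\delta$, and put $w_j=w\circ g_j$. In $C(X,\mz^{\otimes n})$ define
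\begin{equation*}
c_j'=(w_1)_-\otimes\cdots\otimes(w_{j-1})_-\otimes(w_j)_+\otimes|w_{j+1}|\otimes\cdots\otimes|w_n|.
\end{equation*}
If $i<j$, the $i$th factors of $c_i'$ and $c_j'$ are orthogonal. Since $w(0)\leq0$, the function $c_j'$ vanishes off $U_j$. The sum telescopes:
\begin{equation*}
\sum_jc_j'=|w_1|\otimes\cdots\otimes|w_n|-(w_1)_-\otimes\cdots\otimes(w_n)_-.
\end{equation*}
The last term is zero, because $w(1)\geq0$ and at each point some $g_j$ equals $1$. Hence $\|\sum c_j'-k^{\otimes n}\|\leq n\delta$.

Let $f$ be the distribution function of $k^{\otimes n}$, which does not depend on $\delta$. For small $\delta$, the element $\sum f(c_j')=f(\sum c_j')$ is within $\eps/2$ of the uniform element $f(k^{\otimes n})$. Identify $\mz^{\otimes n}$ with $\mz$. By (Z2) we may take $c_j=vf(c_j')v^*$ for a suitable unitary $v\in\mz$.
\end{proof}

\begin{theorem} \label{thm:fields}
If every fiber of a unital $C(X)$-algebra $A$ has property \textup{(C)}, then so does $A$.
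\end{theorem}

\begin{proof}
Fix a test set $\mf$, $\eps>0$ and a uniform $k$. For $x\in X$ apply Lemma \ref{lem:C} to $A_x$ and $k$. Compose the resulting u.c.p.\ map with $A\to A_x$, and lift the order zero map to $A\otimes\mz$. By upper semicontinuity and compactness we obtain an open cover $U_1,\dots,U_n$ of $X$, u.c.p.\ maps $\psi_j:A\to E_j$ and c.p.\ order zero maps $\varphi_j:E_j\to A\otimes\mz$ with
\begin{equation*}
\|(\varphi_j\psi_j(a)-a\otimes k)_x\|\leq\eps\qquad(a\in\mf,\ x\in U_j).
\end{equation*}
Take $c_j$ from Lemma \ref{lem:partition}, and regard them as elements of $C(X)\otimes1\otimes\mz\subseteq A\otimes\mz\otimes\mz$. They are orthogonal and commute with $A\otimes\mz\otimes1$. Therefore
\begin{equation*}
\varphi(y_1,\dots,y_n)=\sum_j(\varphi_j(y_j)\otimes1)c_j
\end{equation*}
is a c.p.\ order zero map on $\bigoplus E_j$. Put $\psi=\bigoplus\psi_j$. For $a\in\mf$ the difference $\varphi\psi(a)-(a\otimes k\otimes1)\sum c_j$ is an orthogonal sum of $n$ terms, each of norm at most $\eps$ in every fiber. So $1\otimes k\otimes k$ is $(\mf,2\eps)$-monochromatic. The diffuse element $k\otimes k$ does not depend on $\mf$ or $\eps$, so $A$ has (C).
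\end{proof}

\section{Gluing along $\mz$-stable fibers} \label{sec:gluing}

A sum of two monochromatic elements normally needs two colors. We show that one color suffices when the second summand is a uniform element from a commuting copy of $\mz$, even if it is scaled by a function that may vanish. Let
\begin{equation*}
D=\{f\in C([0,1],\mz):f(0)\in\C1\},
\end{equation*}
which is the unitization of $C_0(0,1]\otimes\mz$.

\begin{lemma} \label{lem:merge}
Suppose $A$ has property \textup{(C)}, and let $k\in\mz$ be uniform. For every test set $\mf\subseteq A$ and $\eps\in(0,1)$ there are a test set $\mg\supseteq\mf$ and $\delta\in(0,\eps)$ with the following property. If $A\subseteq P$ is a unital inclusion and $e\in P$ is $(\mg,\delta)$-monochromatic with $\|e\|\leq2$, then
\begin{equation*}
e\otimes1+1\otimes tk\in P\otimes D
\end{equation*}
is $(\mf,\eps)$-monochromatic.
\end{lemma}

\begin{proof}
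By (Z2) it is enough to treat one uniform $k$, and it is enough to obtain the error $7\eps$. Let $l\in\mz$ be a diffuse element with the distribution of $\exp(-Y)$, where $Y$ has the Gamma distribution with shape $1/2$ and scale $1$. The sum of two independent copies of $Y$ is a standard exponential variable, so $l\otimes l$ is uniform. We replace $\mz$ by $\mz\otimes\mz$ in the definition of $D$ and take $k=l\otimes l$. Thus $P\otimes D$ consists of the functions in $C([0,1],P\otimes\mz\otimes\mz)$ whose value at $0$ lies in $P\otimes1\otimes1$.

We make two choices that do not involve $P$ or $e$. By Lemma \ref{lem:C} and rescaling, there are a finite dimensional $E'$, a u.c.p.\ map $\psi':A\to E'$ and a c.p.c.\ order zero map $\varphi':E'\to A\otimes1\otimes\mz$ with
\begin{equation} \label{eq:coarse}
\|\varphi'\psi'(x)-x\otimes1\otimes l\|\leq\eps\qquad(x\in\mf).
\end{equation}
By Lemma \ref{lem:path} there is a path $w:[0,3]\to\mz$ of self-adjoint contractions with $\||w(r)|-l\|\leq\eps$ for all $r$, with $w(r)\leq0$ for $r\leq\eps/2$, and with $w(r)\geq0$ for $r\geq\eps$.

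The pair $(\mg,\delta)$ will be specified in the course of the proof, in terms of these choices only. Let $e\in P$ be as in the statement, with maps $\psi:A\to E$ and $\varphi:E\to P$. At a cost of $\delta$ in the final estimate we replace $e$ by $\varphi(1)$. Now $\|e\|\leq3$ and $e$ commutes with $\varphi(E)$. Since $\mg$ is self-adjoint,
\begin{equation} \label{eq:fine}
\|\varphi\psi(x)-xe\|\leq2\delta\quad\text{and}\quad\|[x,e]\|\leq4\delta\qquad(x\in\mg).
\end{equation}
Let $v=w(e)\in C^*(1,e)\otimes\mz$ be the image of $w\in C[0,3]\otimes\mz$ under functional calculus. Define positive elements of $P\otimes D$ by
\begin{equation*}
a=(e-\eps)_+\otimes1\otimes1+t\,v_+\otimes l,\qquad b=t\,v_-\otimes l,\qquad c=t\,v_-\otimes1.
\end{equation*}
Since $w(r)_-=0$ for $r\geq\eps$, we have
\begin{equation} \label{eq:split}
ac=0\qquad\text{and}\qquad\|a+b-(e\otimes1+1\otimes tk)\|\leq2\eps.
\end{equation}
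We approximate $a$ using $\varphi$ and $b$ using $\varphi'$.

The $D$-valued function $r\mapsto(r-\eps)_+1+t\,w(r)_+\otimes l$ vanishes for $r\leq\eps/2$. Dividing it by $r$ shows that $a=(e\otimes1)a'$ for a positive $a'\in C^*(1,e)\otimes D$ with $\|a'\|\leq1+2/\eps$. This element commutes with $\varphi(E)\otimes1$. So $\varphi_a(y)=(\varphi(y)\otimes1)a'$ is a c.p.\ order zero map with $\varphi_a(1)=a$, and its range lies in the hereditary subalgebra generated by $a$. We require $2\delta(1+2/\eps)\leq\eps$. Then \eqref{eq:fine} gives
\begin{equation} \label{eq:a}
\|\varphi_a\psi(x)-xa\|\leq\eps\qquad(x\in\mf).
\end{equation}

Next, given $\eta>0$, we can choose $\mg$ and $\delta$, independently of $P$ and $e$, so that
\begin{equation} \label{eq:comm}
\|[c^{1/2},\varphi'(y)]\|\leq\eta\|y\|\quad(y\in E'),\qquad\|[c^{1/2},x]\|\leq\eta\quad(x\in\mf).
\end{equation}
To see this, approximate $r\mapsto(w(r)_-)^{1/2}$ uniformly on $[0,3]$ by a polynomial with coefficients in the first copy of $\mz$. Approximate the values of $\varphi'$ on a basis of $E'$ by finite sums $\sum x_i\otimes1\otimes z_i$, with $x_i\in A$ contractions. Put all of the $x_i$ and their adjoints into $\mg$, and apply the second inequality of \eqref{eq:fine} with $\delta$ small.

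The c.p.c.\ map $y\mapsto c^{1/2}\varphi'(y)c^{1/2}$ takes values in the hereditary subalgebra $\overline{c(P\otimes D)c}$. By \eqref{eq:comm} it satisfies \eqref{eq:oz} on contractions up to a fixed multiple of $\eta$. By Section \ref{sec:oz}, if $\eta\leq\eps$ is small enough in terms of $E'$ and $\eps$, this map is within $\eps$ of a c.p.c.\ order zero map $\varphi_b:E'\to\overline{c(P\otimes D)c}$. From \eqref{eq:coarse} and \eqref{eq:comm} we get
\begin{equation} \label{eq:b}
\|\varphi_b\psi'(x)-xb\|\leq3\eps\qquad(x\in\mf).
\end{equation}

Since $ac=0$, the ranges of $\varphi_a$ and $\varphi_b$ are exactly orthogonal. Hence $(y,y')\mapsto\varphi_a(y)+\varphi_b(y')$ has order zero on $E\oplus E'$. Compose it with the u.c.p.\ map $\psi\oplus\psi'$. By \eqref{eq:split}, \eqref{eq:a} and \eqref{eq:b} the total error on $\mf$ is at most $6\eps+\delta\leq7\eps$.
\end{proof}

\begin{theorem} \label{thm:glue}
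Let $X$ be a finite dimensional compact metrizable space, and let $A$ be a separable unital $C(X)$-algebra with property \textup{(C)}. Suppose that $A_x$ is $\mz$-stable for all $x$ outside a countable set $S$. If $d\geq1$ and $\dr(A_x)\leq d$ for all $x\in X$, then $\dr(A)\leq d$.
\end{theorem}

\begin{proof}
Fix a test set $\mf$, $\eps\in(0,1)$ and a uniform $k\in\mz$. Choose $(\mg,\delta)$ satisfying Lemma \ref{lem:merge} for both $k$ and $1-k$.

\smallskip\noindent\textbf{Step 1: The walls.}
Let $x\in X$. Apply Lemma \ref{lem:dr} to $A_x$ and lift the order zero maps to $A$. We obtain u.c.p.\ maps $\psi_i^x:A\to E_i^x$ and c.p.\ order zero maps $\varphi_i^x:E_i^x\to A$, for $0\leq i\leq d$, such that
\begin{equation} \label{eq:local}
\big\|\big(\varphi_i^x\psi_i^x(a)-a\varphi_i^x(1)\big)_y\big\|\leq\delta\quad(a\in\mg),\qquad
\Big\|\Big(\sum_i\varphi_i^x(1)-1\Big)_y\Big\|\leq\delta
\end{equation}
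for all $y$ in an open ball around $x$. Since $S$ is countable, we may choose the radius so that the boundary of the ball misses $S$. Cover $X$ by finitely many such balls $U_1,\dots,U_n$, and write $\psi_i^j,\varphi_i^j,E_i^j$ for the data attached to $U_j$. Put
\begin{equation*}
W=\bigcup_j\partial U_j,\qquad V_j=U_j\setminus\big(W\cup\overline{U_1}\cup\cdots\cup\overline{U_{j-1}}\big).
\end{equation*}
The $V_j$ are disjoint open sets with union $X\setminus W$. The closed set $W$ misses $S$, so $A_W$ is $\mz$-stable by Theorem \ref{thm:HRW}.

\smallskip\noindent\textbf{Step 2: A copy of $\mz$ near the walls.}
By (Z3) and the Choi--Effros lifting theorem \cite{ChE}, there are u.c.p.\ maps $\theta_m:\mz\to A$ that induce asymptotically central $*$-homomorphisms into $A_W$. Use separability and upper semicontinuity to choose continuous $h_m:X\to[0,1]$, equal to $1$ on $W$, and supported so close to $W$ that
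\begin{equation*}
\|h_m(\theta_m(zz')-\theta_m(z)\theta_m(z'))\|\to0,\qquad\|h_m[\theta_m(z),a]\|\to0
\end{equation*}
for all $z,z'\in\mz$ and $a\in A$. (If $W$ is empty, take $h_m=0$ and any u.c.p.\ maps $\theta_m$.)

Let $A_\infty=\ell^\infty(A)/c_0(A)$ and $h=(h_m)_m\in A_\infty$. The formula $\Theta(z)=(h_m\theta_m(z))_m$ defines a c.p.c.\ order zero map $\mz\to A_\infty\cap A'$ with $\Theta(1)=h$. So there is a unital $*$-homomorphism $\rho:D\to A_\infty\cap A'$ with $\rho(tz)=\Theta(z)$.

\smallskip\noindent\textbf{Step 3: Approximation away from the walls.}
Each function $(1-h_m)1_{V_j}$ is continuous on $X$. Let $g_j\in A_\infty$ be the class of this sequence of functions. The $g_j$ are orthogonal central positive contractions with sum $1-h$. Put $P=C^*(A,g_1,\dots,g_n)\subseteq A_\infty$ and
\begin{equation*}
e_i=\sum_jg_j\varphi_i^j(1)\in P\qquad(0\leq i\leq d).
\end{equation*}
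The map $(y_j)_j\mapsto\sum_jg_j\varphi_i^j(y_j)$ from $\bigoplus_jE_i^j$ to $P$ has order zero. Together with $\bigoplus_j\psi_i^j$ and \eqref{eq:local}, it shows that $e_i$ is $(\mg,\delta)$-monochromatic in $P$. Also $\|\sum_ie_i-(1-h)\|\leq\delta$ by \eqref{eq:local}, and in particular $\|e_i\|\leq2$.

\smallskip\noindent\textbf{Step 4: Merging colors.}
The algebras $P$ and $\rho(D)$ commute and $D$ is nuclear. Hence $p\otimes f\mapsto p\rho(f)$ defines a $*$-homomorphism $P\otimes D\to A_\infty$ that is the identity on $A$. By Lemma \ref{lem:merge}, the $d+1$ elements
\begin{equation*}
e_0+\Theta(k),\quad e_1+\Theta(1-k),\quad e_2,\ \dots,\ e_d
\end{equation*}
are all $(\mf,\eps)$-monochromatic in $A_\infty$. Their sum is $\sum e_i+h$, which is within $\eps$ of $1$. Lift these elements and their order zero maps to $\ell^\infty(A)$, and pass to a sufficiently late coordinate. This gives $d+1$ elements of $A$ that are $(\mf,2\eps)$-monochromatic and whose sum is within $2\eps$ of $1$. Lemma \ref{lem:dr} finishes the proof.
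\end{proof}

\section{Main Result} \label{sec:main}

Let $G$ be finitely generated and virtually nilpotent, let $N$ be as in Section \ref{sec:groupfacts}, and let $L\leq Z(N)$ be normal in $G$. Then $G$ acts on the torus $\widehat L$ through the finite group $G/N$. The orbit space $\widehat L/G$ is compact, metrizable and finite dimensional, and $C(\widehat L/G)=C^*(L)^G$ is central in $C^*(G)$. So any non-zero quotient $A$ of $C^*(G)$ is a $C(X)$-algebra for a closed set $X\subseteq\widehat L/G$. For an orbit $O\in X$, the map $C^*(L)=C(\widehat L)\to A_O$ factors through $C(O)$. We use this construction with two different choices of $L$.

The second assertion of the next lemma is proved for twisted C*-algebras of nilpotent groups in \cite{EV}; see also \cite{OAI}.

\begin{lemma} \label{lem:structure}
Let $G$ be finitely generated and virtually nilpotent, and let $A$ be a non-zero quotient of $C^*(G)$. Then $A$ has property \textup{(C)}. If $A$ has no non-zero finite dimensional representation, then $A$ is $\mz$-stable.
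\end{lemma}

\begin{proof}
We induct on $h(G)$. If $h(G)=0$ then $A$ is finite dimensional and both claims hold. Otherwise take $L=Z(N)$. By Theorems \ref{thm:fields} and \ref{thm:HRW} it suffices to prove both claims for each fiber $A_O$.

The minimal projections of $C(O)$ give orthogonal projections $q_\chi\in A_O$, $\chi\in O$, with sum $1$ and with $u_gq_\chi u_g^*=q_{g\chi}$. Fix $\chi\in O$, let $H\geq N$ be its stabilizer, and put $B=q_\chi A_Oq_\chi$. Then $A_O\cong M_{|O|}\otimes B$, so it suffices to treat $B$. Since $q_\chi u_gq_\chi=0$ for $g\notin H$, the algebra $B$ is a quotient of $C^*(H)$ in which $L$ acts by $\chi$.

If $\ker\chi$ is non-trivial, then it is an infinite normal subgroup of $H$. In this case $B$ is a quotient of $C^*(H/\ker\chi)$ and the induction hypothesis applies.

If $\chi$ is injective, then its stabilizer $H$ centralizes $L$. By Lemma \ref{lem:faithful}, $B$ is a finite direct sum of simple nuclear C*-algebras with unique tracial states. By Theorem \ref{thm:known}(iii) each summand is quasidiagonal, and is a matrix algebra or $\mz$-stable. This gives the second claim. Each summand has (C) by Lemma \ref{lem:simple}, and hence so does $B$, by Theorem \ref{thm:fields} over a finite space.
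\end{proof}

For the lower bound we induce from a subgroup of finite index, as is done for virtually abelian groups in \cite{CLMW,GKM}. The subgroup $C$ below is needed only for twisted algebras.

\begin{lemma} \label{lem:lower}
Let $G$ be virtually nilpotent and let $C$ be a finite central subgroup. Suppose $\pi_0$ is a finite dimensional unitary representation of $G$ in which $C$ acts by a character $\chi$. For each integer $0\leq s\leq b(G)$ there are $m\geq1$ and a surjective $*$-homomorphism $C^*(G)\to C([0,1]^s,M_m)$ that sends $u_c$ to $\chi(c)1$ for all $c\in C$.
\end{lemma}

\begin{proof}
Let $N$ be a nilpotent normal subgroup of finite index. The group $G$ acts on $\textup{Hom}(N,\R)$ through $G/N$, so there is a finite dimensional invariant subspace $V$ with $\dim V\geq s$. Let $H$ be the kernel of the action on $V$. It is normal of finite index and contains $N$ and $C$. Restriction is an isomorphism $\textup{Hom}(H,\R)\to\textup{Hom}(N,\R)^H$, so we may regard $V$ as a $G$-invariant subspace of $\textup{Hom}(H,\R)$.

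Let $\pi$ be an irreducible subrepresentation of $\pi_0|_H$, of dimension $n$. For $g\in G$ write $g\pi=\pi(g^{-1}\cdot g)$ and put
\begin{equation*}
\Gamma_g=\{\lambda\in V:g\pi\cong e^{i\lambda}\pi\}.
\end{equation*}
This set depends only on $gH$. Taking determinants shows that the difference of any two of its elements lies in $\{\lambda\in V:\lambda(H)\subseteq(2\pi/n)\Z\}$. The latter is a closed subgroup of $V$ containing no line, so it is discrete. Thus $\Gamma_g$ is closed, discrete and countable.

For $g\notin H$ the linear map $\lambda\mapsto\lambda-g\lambda$ is non-zero, so the preimage of $\Gamma_g$ is a null set. Choose $\lambda_0$ outside these finitely many null sets. If $Q\subseteq V$ is a small enough $s$-dimensional cube containing $\lambda_0$, then for $\lambda,\lambda'\in Q$ we have $\lambda'-g\lambda\in\Gamma_g$ only when $g\in H$ and $\lambda=\lambda'$. In other words, $g(e^{i\lambda}\pi)\cong e^{i\lambda'}\pi$ only in that case.

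By Mackey's criterion the representations $\textup{Ind}_H^G(e^{i\lambda}\pi)$, $\lambda\in Q$, are irreducible and pairwise inequivalent. Once coset representatives are fixed, they act on $\C^m$ with $m=n[G:H]$ and depend continuously on $\lambda$. They therefore define a $*$-homomorphism $C^*(G)\to C(Q,M_m)$, which is onto by the Stone--Weierstrass theorem for type I C*-algebras \cite[Section 11.1]{Dixmier}. Every $\lambda$ vanishes on the finite group $C$, so $C$ acts by $\chi$.
\end{proof}

\begin{theorem} \label{thm:quotient}
Let $G$ be finitely generated and virtually nilpotent, and let $A$ be a non-zero quotient of $C^*(G)$. Then $\dr(A)\leq b(G)$, and
\begin{equation*}
\nd(A)=\dr(A)=\begin{cases}0&\text{if $A$ is AF,}\\ \max\{1,\fd(A)\}&\text{otherwise.}\end{cases}
\end{equation*}
\end{theorem}

\begin{proof}
In view of Section \ref{sec:dim} we only have to prove that $\dr(A)\leq d$, where
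\begin{equation*}
d=\min\big\{b(G),\max\{1,\fd(A)\}\big\}.
\end{equation*}
We induct on $h(G)$. If $N$ is abelian then $A$ is subhomogeneous, and Theorem \ref{thm:known} gives $\dr(A)=\fd(A)\leq\nd(C^*(G))=b(G)$. This includes the case $h(G)=0$.

Suppose $N$ is not abelian. Then $G$ is infinite, so $d\geq1$. Let $L$ be the last non-trivial term of the lower central series of $N$. It is normal in $G$ and
\begin{equation*}
L\leq Z(N)\cap[N,N].
\end{equation*}
Regard $A$ as a $C(X)$-algebra with $X\subseteq\widehat L/G$. Let $S\subseteq X$ be the countable set of orbits of characters of finite order.

\smallskip\noindent\textbf{Case 1:} $O\in S$.
Let $m$ be the order of the characters in $O$. Then $L^m=\{z^m:z\in L\}$ is an infinite normal subgroup of $G$, and $A_O$ is a quotient of $C^*(G/L^m)$. We have $h(G/L^m)<h(G)$, and $b(G/L^m)=b(G)$ because $L^m\leq[N,N]$. Since $\fd(A_O)\leq\fd(A)$, the induction hypothesis gives $\dr(A_O)\leq d$.

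\smallskip\noindent\textbf{Case 2:} $O\notin S$.
Suppose $A_O$ had a non-zero finite dimensional representation. Its restriction to $N$ would contain an irreducible representation $\pi$, say of dimension $n$, in which $L$ acts by some $\chi\in O$. As $L\leq[N,N]$, we would get $\chi^n=\det\pi|_L=1$, contrary to $O\notin S$. So Lemma \ref{lem:structure} shows that $A_O$ is $\mz$-stable and has (C). By Lemma \ref{lem:C}, $\dr(A_O)\leq1\leq d$.

\smallskip
Finally $A$ has (C) by Lemma \ref{lem:structure}, and Theorem \ref{thm:glue} gives $\dr(A)\leq d$.
\end{proof}

\begin{theorem} \label{thm:main}
Let $G$ be a virtually nilpotent group, not necessarily finitely generated. Then
\begin{equation*}
\nd(C^*(G))=\dr(C^*(G))=b(G).
\end{equation*}
In particular, if $G$ is nilpotent then both invariants equal the torsion free rank of $G/[G,G]$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:lower} with $C$ and $\pi_0$ trivial. Since $C([0,1]^s,M_m)$ has nuclear dimension $s$, we get $\nd(C^*(G))\geq b(G)$.

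For the upper bound we may assume $b(G)<\infty$. Let $N$ be a nilpotent subgroup of finite index, and choose a finite set $F\subseteq N$ whose image spans $(N/[N,N])\otimes\Q$. If $G'\leq G$ is finitely generated and contains $F$, then $b(G')=b(G'\cap N)=b(N)$ by Section \ref{sec:groupfacts}. So $\dr(C^*(G'))\leq b(G)$ by Theorem \ref{thm:quotient}. The algebras $C^*(G')$ form a directed family with dense union in $C^*(G)$, and hence $\dr(C^*(G))\leq b(G)$.
\end{proof}

\subsection{Application to Twisted Group C*-algebras}

Part (i) below was proved for virtually abelian groups in \cite{GKM}. In part (ii), $\mz$-stability for nilpotent groups is contained in \cite{EV}, and the corresponding bound on nuclear dimension then follows from \cite{OAI}.

\begin{theorem} \label{thm:twisted}
Let $G$ be finitely generated and virtually nilpotent, and let $\sigma$ be a $\T$-valued $2$-cocycle on $G$.
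\begin{enumerate}
\item[(i)] If $[\sigma]\in H^2(G,\T)$ has finite order, then
\begin{equation*}
\nd(C^*(G,\sigma))=\dr(C^*(G,\sigma))=b(G).
\end{equation*}
\item[(ii)] If $[\sigma]$ has infinite order, then $C^*(G,\sigma)$ is $\mz$-stable and has decomposition rank at most $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) If $[\sigma]$ has order $n$, then after changing $\sigma$ by a coboundary we may assume that it takes values in the group $C$ of $n$th roots of unity. Let $\widetilde G$ be the corresponding central extension of $G$ by $C$. It is finitely generated and virtually nilpotent, and $b(\widetilde G)=b(G)$. The algebra $C^*(G,\sigma)$ is the quotient of $C^*(\widetilde G)$ by the relations $u_c=c1$, so Theorem \ref{thm:quotient} gives the upper bound.

Since $\widetilde G$ has a torsion free normal subgroup of finite index, $C$ embeds in a finite quotient of $\widetilde G$. Inducing the character $c\mapsto c$ to this quotient gives a representation $\pi_0$ as in Lemma \ref{lem:lower}, and that lemma gives the lower bound.

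(ii) The canonical unitaries of a finite generating set of $G$ generate a group that is a central extension of $G$. So $C^*(G,\sigma)$ is a quotient of the C*-algebra of a finitely generated virtually nilpotent group. If it had a unital representation of dimension $n$, then taking determinants would show that $\sigma^n$ is a coboundary. Now apply Lemmas \ref{lem:structure} and \ref{lem:C}.
\end{proof}

\subsubsection{Unitriangular and free nilpotent groups}
Let $U_n$ be the group of $n\times n$ upper unitriangular integer matrices. Its Hirsch number is $n(n-1)/2$ and its abelianization is $\Z^{n-1}$. Hence $C^*(U_n)$ has nuclear dimension and decomposition rank $n-1$. For $U_4$ the value is $3$, where the bounds of \cite{EM} and \cite{EGM} are $72{,}000{,}000$ and $1439$. For the free nilpotent group on $n$ generators the value is $n$, whatever the nilpotency class.

\section{Questions and Comments}

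Theorem \ref{thm:main} does not extend to polycyclic groups, even if one considers only nuclear dimension and interprets $b(G)$ as the largest first Betti number of a subgroup of finite index. Let $\alpha\in SL_2(\Z)$ be hyperbolic, and let $G=(\Z^2)^n\rtimes\Z$, with $\Z$ acting by $\alpha$ on each factor. No power of $\alpha$ has eigenvalue $1$, so every subgroup of finite index has first Betti number $1$. On the other hand, let $O\subseteq\T^2$ be the orbit of a non-zero point homoclinic to $0$ for the dual action. Then $O\times\T^{2n-2}$ is a locally closed invariant subset of $\T^{2n}$, and it gives a subquotient of $C^*(G)$ isomorphic to $C(\T^{2n-2})\otimes\mathcal K$. So $\nd(C^*(G))\geq2n-2=h(G)-3$. This suggests the following sharpening of \cite{EW}.

\begin{question}
Is $\nd(C^*(G))\leq h(G)$ for every virtually polycyclic group $G$?
\end{question}

Sections \ref{sec:fields} and \ref{sec:gluing} make no use of groups. For example, Lemma \ref{lem:simple}, Theorem \ref{thm:fields} and Lemma \ref{lem:C} give $\dr(C(X)\otimes\mz)\leq1$ for every compact metrizable $X$, where \cite{TiW} gives $2$. It would be useful to know how restrictive property (C) is. A positive answer to the next question would remove it from the hypotheses of Theorem \ref{thm:glue}.

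\begin{question}
Does every separable unital C*-algebra of finite decomposition rank have property \textup{(C)}?
\end{question}

\end{document}
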